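# Exponential error terms for negatively curved manifolds of finite volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a lattice of a Hadamard manifold $X$ of pinched negative curvature and bounded geometry. We prove that the orbits of $\Gamma$ equidistribute with an exponential error term if and only if every parabolic subgroup has critical exponent less than $\delta(\Gamma)$. The Bowen–Margulis measure is then exponentially mixing. For such lattices, $\operatorname{vol}B(x,R)=m(x)e^{\delta(\Gamma)R}(1+O(e^{-\epsilon R}))$ if and only if the volume of cuspidal horoballs grows at a rate less than $\delta(\Gamma)$. This includes the $1/4$-pinched case, but neither the dimension nor the pinching is restricted.

## 1. Introduction

Let $X$ be a smooth Hadamard manifold of dimension $n\ge2$ with $-b^2\le K_X\le-a^2<0$. Let $\Gamma$ be a torsion-free lattice with critical exponent $\delta$, and put $\bar X=\Gamma\backslash X$. For compact $\bar X$, Margulis [Ma] obtained
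$$v_\Gamma(x,y,R)=\#\{\gamma: d(x,\gamma y)\le R\}\sim c_\Gamma(x,y)e^{\delta R},\qquad v_X(x,R)=\operatorname{vol}B(x,R)\sim m(x)e^{\delta R}.$$
Roblin [Ro] extended the first formula to all lattices whose Bowen–Margulis measure $\mu_{BM}$ is finite.

The second formula is more sensitive to the cusps. Fix $o\in X$. For a maximal parabolic subgroup $P$, let $\delta^\pm(P)$ be the upper and lower growth rates of its orbits. Let $\mathcal F_P(R)$ be the volume of the part of $B(o,R)$ inside a fixed $P$-invariant horoball, and set
$$\omega(P)=\limsup_{R\to\infty} R^{-1}\ln\mathcal F_P(R)\ \ge\ \delta^+(P).$$
The lattice is *exotic* if $\delta^+(P)=\delta$ for some $P$, and *sparse* if $\delta^+(P)>2\delta^-(P)$ for some $P$. Dal'Bo, Peigné, Picaud and Sambusetti [DPPS] proved that $v_X\sim m(x)e^{\delta R}$ when $\Gamma$ is neither exotic nor sparse, and deduced their theorem on $1/4$-pinched manifolds. Their result gives no rate. This raises the question: *for which lattices is the convergence exponentially fast?*

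For compact surfaces, exponential error terms are due to Pollicott and Sharp [PSh], after Dolgopyat [Do]. For compact manifolds of higher dimension, $\mu_{BM}$ was shown to be exponentially mixing under a pinching condition in [GLP], and in general by Stoyanov [St]. With cusps, the theorems of Li–Pan [LP] and Khalil [Kh] concern locally symmetric spaces. Guedes Bonthonneau and Weich [GW] construct resonances when the cusps are hyperbolic, without a rate of mixing. To our knowledge, no exponential estimate was available for lattices in variable curvature with cusps, even for surfaces.

We say that $X$ has *bounded geometry* if each covariant derivative of its curvature tensor is bounded. This is automatic if $\bar X$ is compact, or locally symmetric outside a compact set. Write $|z|=d(o,z)$ and $|\gamma|=|\gamma o|$. Let $(z|w)$ be the Gromov product at $o$, and $D(z,w)=e^{-a(z|w)}$. Let $\mathrm{Lip}$ be the Banach algebra of functions on $X$ with
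$$\|f\|=\sup|f|+\sup|f(z)-f(w)|/D(z,w)<\infty .$$
These functions extend to $X(\infty)$. Let $(\mu_x)$ be the Patterson measures, normalized so that $\mu=\mu_o$ is a probability.

**Theorem 1.1.** *If $X$ has bounded geometry, the following are equivalent:*

*(a) $\Gamma$ is not exotic;*

*(b) $\mu_{BM}$ is finite, and there is $\epsilon>0$ such that, for all $f,f'\in\mathrm{Lip}$,*
$$\sum_{|\gamma|\le R}f(\gamma o)f'(\gamma^{-1}o)=\frac{\mu(f)\mu(f')}{\delta\|\mu_{BM}\|}e^{\delta R}+O\big(\|f\|\|f'\|e^{(\delta-\epsilon)R}\big).$$
*In this case, for some $\epsilon>0$, we have $v_\Gamma(x,y,R)=c_\Gamma(x,y)e^{\delta R}+O_{x,y}(e^{(\delta-\epsilon)R})$. Moreover, the geodesic flow $(g_t)$ satisfies, for $u,v\in C^2_c(U\bar X)$,*
$$\int u\cdot v\circ g_t\,d\mu_{BM}=\frac{\mu_{BM}(u)\,\mu_{BM}(v)}{\|\mu_{BM}\|}+O_{u,v}(e^{-\epsilon t}).$$

**Theorem 1.2.** *Suppose that $X$ has bounded geometry and $\Gamma$ is not exotic. Then*
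$$v_X(x,R)=m(x)e^{\delta R}+O_x(e^{(\delta-\epsilon)R})$$
*holds for some $\epsilon>0$ and all $x$ if and only if $\omega(P)<\delta$ for every $P$.*

**Corollary 1.3.** *In bounded geometry, all these estimates hold if $\Gamma$ is neither exotic nor sparse. In particular they hold if $b^2\le4a^2$.*

The main theorem of [DPPS] is stated for metrics that are only asymptotically $1/4$-pinched, by reduction to the non-exotic, non-sparse case. We do not use that form: the inequality $\delta\ge(n-1)a$ behind the reduction requires the upper curvature bound on all of $X$.

Bounded geometry is not assumed in [DPPS], and we do not know whether the error terms survive without it. For the leading term it is not needed, and the argument of [DPPS] can be completed to an exact criterion.

**Theorem 1.4.** *Suppose only that $\mu_{BM}$ is finite. Then $e^{-\delta R}v_X(x,R)$ tends to $m(x)=\int_{\bar X}c_\Gamma(x,y)\,dy\in(0,\infty]$. The limit is finite if and only if $\int_0^\infty e^{-\delta R}\mathcal F_P(R)\,dR<\infty$ for every $P$, and then $m\in L^1(\bar X)$.*

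The central step is an oscillatory estimate for the Gromov product (§4), of the kind known as a fractal uncertainty principle [BD, DJ]. Its proof combines Dolgopyat's majorants with an Erdős–Kahane count of exceptional frequencies. As in [Kh], that count is played against a Frostman bound. The lack of conformality is handled by a deterministic statement about polynomials on horospheres (§3). Polynomial approximation along invariant manifolds also appears in [TZ]. In §5 we continue the Poincaré series without using a coding, and §6 proves the theorems.

NOTATIONS. Constants $C$ may change from line to line. We write $\operatorname{osc}_Af=\sup_Af-\inf_Af$. The point at distance $t$ from $o$ on $[o,z]$ is $z(t)$, and $\bar z\in X(\infty)$ is the endpoint of a ray from $o$ through $z$. The Busemann function is $\beta_\eta(x)=|x|-2(x|\eta)$.

## 2. Cusp excursions and the Patterson measure

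By [NS, Theorems 4.2 and 5.1], $D$ extends to $X\cup X(\infty)$ and satisfies the triangle inequality. On $X(\infty)$ it is a distance, with balls $B(\xi,\rho)$. Since $D(z,\bar z)=e^{-a|z|}\le D(z,w)$, we have $D(\bar z,\bar w)\le3D(z,w)$. The definitions and the comparison theorems give
$$D(gz,gw)=\frac{e^{-a|g|}D(z,w)}{D(g^{-1}o,z)D(g^{-1}o,w)},\tag{2.1}$$
$$e^{-b(\xi|\eta)_x}\le\sin\tfrac12\angle_x(\xi,\eta)\le e^{-a(\xi|\eta)_x},\qquad 0\le d(x,[z,w])-(z|w)_x\le C.\tag{2.2}$$

We use the following classical results.

(a) [Bo] There is a $\Gamma$-invariant family of disjoint horoballs, not containing $o$, with finitely many orbits. Their stabilizers are the maximal parabolic subgroups and act cocompactly on their boundaries. Every point not interior to one of them is within some fixed distance $r_0$ of $\Gamma o$.

(b) (Shadow lemma, see [Ro].) We have $\#\{|g|\le t\}\le Ce^{\delta t}$. With constants depending on $d_0$,
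$$\mu(B(\xi,e^{-at}))\asymp e^{-\delta t}\quad\text{if } d(\xi(t),\Gamma o)\le d_0.\tag{2.3}$$

(c) [DOP] If $\Gamma$ is not exotic, then $\mu_{BM}$ is finite and $\mu$ has no atoms.

(d) [Ro, Théorème 4.1.1] If $\mu_{BM}$ is finite and $f,f'\in\mathrm{Lip}$, then
$$e^{-\delta R}\sum_{d(x,\gamma y)\le R}f(\gamma y)f'(\gamma^{-1}x)\longrightarrow\frac{\mu_x(f)\mu_y(f')}{\delta\|\mu_{BM}\|}.\tag{2.4}$$

*Until the end of §5, $\Gamma$ is not exotic.* Fix $\kappa>0$ with $\delta^+(P)<\delta-2\kappa$ for all $P$. Let $\Pi_r$ be the set of $g$ such that $o$ and $go$ are within distance $r$ of a common horoball of the family. It is a finite union of cosets of parabolic subgroups, so
$$\#\{g\in\Pi_r:|g|\le t\}\le C_re^{(\delta-2\kappa)t}.\tag{2.5}$$
Estimates like the next one are familiar for strongly positively recurrent flows [GST].

**Lemma 2.1.** *(i) For every $\epsilon>0$ there are $d_0,c'>0$ with the following property. Outside a set of $\xi$ of measure $O(e^{-c'T})$, the segment $\xi([0,T])$ spends time at most $\epsilon T$ at distance more than $d_0$ from $\Gamma o$.*

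*(ii) There is $\kappa_1>0$ such that $\mu(B(\xi,\rho))\le C\rho^{\kappa_1}$ for all $\xi,\rho$.*

**Proof.** (i) For large $d_0$, a point of the ray at distance more than $d_0$ from $\Gamma o$ belongs to an excursion of length at least $d_0+1$ in a horoball. Almost every ray has only finite excursions. Record the integer parts $s_1<t_1\le\dots\le s_k<t_k$ of the endpoints of those long excursions which start before $T$.

Given these integers, (b) and (2.5) leave at most $C^ke^{\delta t_k-2\kappa\sum(t_i-s_i)}$ choices of orbit points $r_0$-close to the successive endpoints. By (2.3), the corresponding rays have measure at most $C^ke^{-2\kappa\sum(t_i-s_i)}$, with $C$ independent of $d_0$. An exceptional ray has $\sum(t_i-s_i)\ge\epsilon T/2$. So the exceptional set has measure at most
$$e^{-\kappa\epsilon T/2}\Big(1+C\sum_{l\ge d_0}e^{-\kappa l}\Big)^{T+1}.$$
This decays exponentially if $d_0$ is large.

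(ii) Write $\rho=e^{-aT}$ and apply (i) with $\epsilon=1/3$. Either the ball lies in the exceptional set, or it contains some $\xi'$ with $d(\xi'(t),\Gamma o)\le d_0$ for some $t\in[T/2,T]$. In the second case its measure is $O(e^{-\delta T/2})$ by (2.3). $\Box$

## 3. Polynomials on horospheres

*In §§3–5, $X$ has bounded geometry.*

**Lemma 3.1.** *For each $k\ge1$, $|\nabla^k\beta_\eta|$ is bounded uniformly on $X$ and in $\eta$.*

**Proof.** It suffices to bound the derivatives of $f=d(z,\cdot)$ on $\{f\ge1\}$, uniformly in $z$. Bounded geometry gives this on $\{f=1\}$. The case $k\le2$ is Hessian comparison, which also gives $\nabla^2f\ge a$ on $\nabla f^\perp$.

Argue by induction. Differentiating $|\nabla f|^2=1$ $k-1$ times bounds the components of $\nabla^kf$ having one argument $\nabla f$. Differentiating $k$ times gives
$$\nabla_{\nabla f}\nabla^kf+\sum_i\nabla^kf(\dots,\nabla_{e_i}\nabla f,\dots)=O(1).$$
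So along rays from $z$, the restriction $S$ of $\nabla^kf$ to $\nabla f^\perp$ satisfies $|S|'\le-ka|S|+C$. Hence it stays bounded. $\Box$

By interpolation between derivatives, on every unit ball $B$,
$$\sup_B|\nabla(\beta_\eta-\beta_{\eta'})|\le C\big(\operatorname{osc}_B(\beta_\eta-\beta_{\eta'})\big)^{0.9}.\tag{3.1}$$

Fix $r>0$ and $\xi,\eta_0\in X(\infty)$ with $(\xi|\eta_0)\le r$. All constants below are uniform in $\xi,\eta_0$. A *line* is a geodesic issuing from $\eta_0$. Parametrize the line ending at $\xi$ as $p_t$, with $d(p_t,\xi(t))\to0$.

Let $\Sigma_t$ be the disc of radius $r_1$ about $p_t$ in the horosphere centred at $\eta_0$. By Lemma 3.1 we can fix $r_1$ so that normal coordinates on these discs are uniformly smooth. Let $\Omega_t$ be the set of endpoints of the lines through $\Sigma_t$, and let $B_t$ be the unit ball about $\xi(t)$. There is $C_0$ such that, for large $t$:

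* **(L1)** $\Omega_t\subset B(\xi,e^{-a(t-C_0)})$.
* **(L2)** Lines ending at $\xi',\xi''\in B(\xi,2e^{-a(t-C_0)})$ cross the horosphere of $p_t$ at distance at most $Ce^{at}D(\xi',\xi'')$ from each other.
* **(L3)** Lines through $\Sigma_{t+C_0}$ meet $B_t$, and lines meeting $B_t$ cross $\Sigma_{t-C_0}$.

These are standard comparison estimates [HI]. For (L2), two rays from $x$ are at distance at most $a^{-1}e^{au-a(\xi'|\xi'')_x}$ at time $u$; let $x\to\eta_0$.

Let $\pi_{t,s}:\Sigma_{t+s}\to\Sigma_t$ be the projection along lines. Its differential multiplies lengths by factors between $e^{-bs}$ and $e^{-as}$ [HI]. For $k\ge1$, in coordinates,
$$|d^k\pi_{t,s}|\le C_ke^{-as},\qquad |d^k\pi_{t,s}^{-1}(0)|\le C_ke^{kbs}.$$
To see this, write $\pi_{t,s}$ as a product of maps with $s\le1$, whose derivatives are bounded by Lemma 3.1. For $k\geq2$, the chain rule and induction on $k$ bound the two quantities by $C\sum_{j\le s}e^{-a(s-j)}e^{-2aj}$ and $C\sum_{j\le s}e^{b(s-j)}e^{kbj}$.

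Extend functions on $\Sigma_{t_0}$ to be constant along lines. Given $N$, let $\|\zeta\|_t$ be the supremum on $\Sigma_t$ of the partial derivatives of $\zeta$ of orders $1,\dots,N$. For $K<N$, let $[\zeta]_{K,t}$ be the largest modulus at $p_t$ of those of orders $1,\dots,K$. With $C=C(N)$, the chain rule gives
$$\|\zeta\|_{t+s}\le Ce^{-as}\|\zeta\|_t,\qquad[\zeta]_{K,t}\le Ce^{Kbs}[\zeta]_{K,t+s},\tag{3.2}$$
$$\|\zeta\|_{t+s}\le C\big([\zeta]_{K,t}+e^{-Kas}\|\zeta\|_t\big).\tag{3.3}$$
For (3.3), note that $d^j\zeta$ enters the chain rule with a factor $O(e^{-jas})$. For $j\le K$, Taylor's formula bounds it on the image of $\pi_{t,s}$ by $C([\zeta]_{K,t}+e^{-(K+1-j)as}\|\zeta\|_t)$.

Let $\mathcal V$ be the space of polynomials of degree at most $k_0$ on $\Sigma_{t_0}$ vanishing at the centre, and $q=\dim\mathcal V$. Given $N$ and $\ell$, put $t_j=t_0+j\ell$ and $|\zeta|_j=\|\zeta\|_{t_j}$. Let $\mathbb B_j\subset\mathcal V$ be the unit ball of $|\cdot|_j$, and set
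$$\Delta_j=\ln(\operatorname{vol}\mathbb B_{j+1}/\operatorname{vol}\mathbb B_j).$$
The norms may drop abruptly at certain steps. The next proposition says that these steps contribute little in total.

**Proposition 3.2.** *Given $k_0$ and $0<\epsilon\le a/10$, there are $N,\ell$ and $\Lambda\ge1$, independent of $\xi,\eta_0,t_0$, with the following properties. First, $|\cdot|_{j+1}\le e^{-a\ell/2}|\cdot|_j\le\frac15|\cdot|_j$. Second, for every $J\ge1$ there is $G\subset\{0,\dots,J-1\}$ such that:*

*(i) for $j\in G$, we have $\Delta_j\le\Lambda$, and $|\zeta|_j\le\Lambda\operatorname{osc}_{\frac12\Sigma_{t_j}}\zeta$ for all $\zeta\in\mathcal V$;*

*(ii) $\sum_{j<J,\ j\notin G}\Delta_j\le\epsilon J\ell$.*

**Proof.** If $\mathbb B\subset\mathbb B'$ are the unit balls of two norms on $\mathcal V$, then
$$|\zeta|_{\mathbb B}\le q\,\frac{\operatorname{vol}\mathbb B'}{\operatorname{vol}\mathbb B}\,|\zeta|_{\mathbb B'}.\tag{3.4}$$
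Indeed, the volume of a symmetric convex body lies between $1/q$ and $1$ times the product of its central chord along $\zeta$ and the measure of its projection along $\zeta$.

Take an integer $I\ge60q^2b^2k_0/(a\epsilon)$ and $N=2^Ik_0$. Enlarge $C=C(N)\ge3$ so that $|\cdot|_0\le C[\cdot]_{k_0,t_0}$ on $\mathcal V$. Choose $\ell$ with $e^{a\ell/2}\ge2qC$. The first property follows from (3.2).

For $K=2^ik_0$ with $0\le i<I$, put
$$E_j=\ln\big(\operatorname{vol}\{[\cdot]_{K,t_j}\le1\}/\operatorname{vol}\mathbb B_j\big)\ge0 .$$
By the choice of $C$ and by (3.2),
$$E_0\le qbK\ell,\qquad E_{j+1}\le E_j-\Delta_j+2qbK\ell.\tag{3.5}$$
Taking $K=k_0$ gives $\sum_{j<J}\Delta_j\le3qbk_0J\ell$.

Let $\mathcal J_K=\{j<J:E_j>qbK\ell\}$. If $j\in\mathcal J_K$, some $\zeta$ has $[\zeta]_{K,t_j}<e^{-bK\ell}|\zeta|_j$. By (3.3), $|\zeta|_{j+1}\le2Ce^{-aK\ell}|\zeta|_j$. Then (3.4) gives $\Delta_j\ge aK\ell/2$. Summing over the dyadic values of $K$,
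$$\sum_KK\ell\,\#\mathcal J_K\le\frac4a\sum_{j<J}\Delta_j .$$
So some $K$ has $K\ell\,\#\mathcal J_K\le12qbk_0J\ell/(aI)$. Let $G$ be the complement of this $\mathcal J_K$.

For $j\in G$, (3.5) gives $\Delta_j\le3qbK\ell$, and (3.4) gives $|\zeta|_j\le qe^{qbK\ell}[\zeta]_{K,t_j}$. Since $K<N$, interpolation gives $[\zeta]_{K,t_j}\le\theta|\zeta|_j+C_\theta\operatorname{osc}_{\frac12\Sigma_{t_j}}\zeta$ for any $\theta>0$. This proves (i).

Finally, $0\in G$, and $E_j\le3qbK\ell$ at the first index of each maximal interval of $\mathcal J_K$. Summing (3.5) over these intervals gives $\sum_{j\in\mathcal J_K}\Delta_j\le5qbK\ell\,\#\mathcal J_K\le\epsilon J\ell$. $\Box$

Since $\Delta_j\ge a\ell/2$, at most $J/5$ indices lie outside $G$. Suppose that $J\ge10$ and $t_0\le t\le t'\le t_0+J\ell/2$. Apply (3.4) between the last $t_j\le t$ and the first $t_{j'}\ge t'$ with $j'\in G$. Then (i) and (ii) give
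$$\operatorname{osc}_{\Sigma_t}\zeta\le C_\epsilon\, e^{\epsilon J\ell+\Lambda(t'-t)/\ell}\operatorname{osc}_{\Sigma_{t'}}\zeta\qquad(\zeta\in\mathcal V).\tag{3.6}$$

## 4. Oscillation of the Gromov product

**Proposition 4.1.** *For each $r>0$ there are $C,\kappa_0>0$ with the following property. Let $U,V\subset X(\infty)$ be Borel sets with $(\xi|\eta)\le r$ on $U\times V$. Then for Borel $|\psi|\le1$ and $|\lambda|\ge1$,*
$$\int_V\Big|\int_U\psi(\xi)e^{-2i\lambda(\xi|\eta)}d\mu(\xi)\Big|^2d\mu(\eta)\le C|\lambda|^{-\kappa_0}.$$

We may assume that $\lambda$ is large and positive. Put $T=\ln\lambda$ and $\phi_\eta=-2\lambda\min\{(\cdot|\eta),r+1\}$, and extend $\psi$ by zero. The proof needs three lemmas.

**Coherent phases.** Let $\mathcal Q_0=\{X(\infty)\},\mathcal Q_1,\dots,\mathcal Q_{\bar k}$ be finite Borel partitions, each refining the previous one. Let $Q_k(\xi)$ be the atom of $\mathcal Q_k$ containing $\xi$. For $Q\in\mathcal Q_k$ of positive measure and bounded real Borel functions $\phi,\theta$, define
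$$\|\theta\|_Q=\max\{2^{j-k}\operatorname{osc}_{Q''}\theta:\ j\ge k,\ Q''\in\mathcal Q_j,\ Q''\subset Q\},$$
$$F_Q(\phi)=\frac1{\mu(Q)}\int_Q\psi e^{i\phi}d\mu,\qquad\Phi_Q(\phi)=\sup_\theta\frac{|F_Q(\phi+\theta)|}{1+\|\theta\|_Q}.$$
Let $\mathbb E$ denote the $\mu$-weighted average over the atoms $Q'\subset Q$ of $\mathcal Q_{k+1}$. Since $\|\theta\|_{Q'}\le\frac12\|\theta\|_Q$,
$$|F_Q(\phi+\theta)|\le(1+\tfrac12\|\theta\|_Q)\,\mathbb E\,\Phi_{Q'}(\phi).\tag{4.1}$$
In particular $\Phi_Q^2\le\mathbb E\,\Phi_{Q'}^2$. Given a small $c>0$, call $\phi$ *coherent* on $Q$ if $\Phi_Q(\phi)^2>(1-c)\mathbb E\,\Phi_{Q'}(\phi)^2$. On the last partition, $\Phi_Q^2\le\mu(U\cap Q)/\mu(Q)$. Iterating,
$$\Big|\int_U\psi e^{i\phi}d\mu\Big|^2\le\int_U(1-c)^{\#\{k<\bar k\,:\ \phi\text{ is not coherent on }Q_k(\xi)\}}d\mu(\xi).\tag{4.2}$$

**Lemma 4.2.** *There is an absolute constant $C_1\ge1$ such that the following holds for $\alpha,\alpha'\in(0,\frac12)$ and $c\le c(\alpha,\alpha')$. If $\phi_1,\phi_2$ are coherent on $Q\in\mathcal Q_k$ and $\theta=\phi_2-\phi_1$, then for some $z\in\mathbb C$,*
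$$\mu\{\xi'\in Q:\ \|\theta\|_{Q_{k+1}(\xi')}\le\alpha,\ |e^{i\theta(\xi')}-z|>C_1\alpha\}\le\alpha'\mu(Q).$$

**Proof.** First, for any atom $Q$, any $\xi'\in Q$ and $\|\theta\|_Q\le1$,
$$|F_Q(\phi+\theta)-e^{i\theta(\xi')}F_Q(\phi)|\le C\|\theta\|_Q\Phi_Q(\phi).\tag{4.3}$$
Indeed, $g(u)=F_Q\big(\phi+u(\theta-\theta(\xi'))/\|\theta\|_Q\big)$ is the Fourier transform of a measure on $[-1,1]$, and $|g(u)|\le(1+|u|)\Phi_Q(\phi)$. So $g'$ is the convolution of $g$ with a fixed Schwartz function, and $|g'|\le C\Phi_Q(\phi)$ on $[0,1]$.

Now let $\phi$ be coherent on $Q$. Choose $\theta_0$ with $|F_Q(\phi+\theta_0)|\ge(1-c)(1+\|\theta_0\|_Q)\Phi_Q(\phi)$. Then (4.1) forces $\|\theta_0\|_Q=O(c)$, and (4.3) gives $|F_Q(\phi)|\ge(1-O(c))\Phi_Q(\phi)$. Consequently, at $\phi$,
$$\mathbb E|F_{Q'}-F_Q|^2+\mathbb E(\Phi_{Q'}^2-|F_{Q'}|^2)=\mathbb E\,\Phi_{Q'}^2-|F_Q|^2=O(c)|F_Q|^2 .$$
Both integrands are nonnegative. So, apart from atoms $Q'$ of total relative measure $O(c/\alpha^2)$, we have $|F_{Q'}/F_Q-1|\le\alpha$ and $\Phi_{Q'}\le2|F_{Q'}|$.

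Apply this to $\phi_1$ and $\phi_2$, and put $z=F_Q(\phi_2)/F_Q(\phi_1)$. Let $Q'$ be a remaining atom with $\|\theta\|_{Q'}\le\alpha$. The ratio $F_{Q'}(\phi_2)/F_{Q'}(\phi_1)$ equals $z(1+O(\alpha))$. By (4.3), it also equals $e^{i\theta(\xi')}+O(\alpha)$ for every $\xi'\in Q'$. $\Box$

**Polynomial approximation.** Fix $\xi\in U$, and define pseudo-distances on $V$ by
$$\rho_t(\eta,\eta')=\operatorname{osc}_{B_t}(\beta_\eta-\beta_{\eta'}).$$
By (2.2), $\rho_t\le Ce^{-at}$. Put $\tau=a/(40b^2)$ and $k_0=\lceil3/(a\tau)\rceil$. Given $t\in[T/(2b),T/a]$ and $\eta_0\in V$, we use §3 with
$$t_0=t-\tau T,\qquad J=\lceil2T/(a\ell)\rceil.$$
Let $\zeta_\eta\in\mathcal V$ be the Taylor polynomial of $\beta_\eta-\beta_{\eta_0}$ on $\Sigma_{t_0}$, without its constant term. Its coefficients are bounded.

**Lemma 4.3.** *(i) On the lines meeting $B_t$, from $\Sigma_{t_0}$ onwards and including their endpoints,*
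$$\beta_\eta-\beta_{\eta_0}=\zeta_\eta+\mathrm{const}+O\big(\lambda^{-3}+\rho_t(\eta,\eta_0)^{1.7}\big).$$
*(ii) There is $\tau'>0$ such that, for large $\lambda$, $\rho_{t+\tau'T}(\eta,\eta_0)\le\lambda^{-0.9}$ implies $\rho_t(\eta,\eta_0)\le\lambda^{-0.7}$.*

**Proof.** Write $\rho=\rho_t(\eta,\eta_0)$, so that $\rho\le C\lambda^{-a/(2b)}$.

(i) These lines cross $\Sigma_{t_0}$ within $C\lambda^{-a\tau}$ of the centre. There the Taylor remainder is $O(\lambda^{-3})$.

Along a line, let $\vartheta$ be the angle between $\nabla\beta_\eta$ and $\nabla\beta_{\eta_0}$. The derivative of $\beta_\eta-\beta_{\eta_0}$ is $\cos\vartheta-1$. Hessian comparison gives $a\sin^2\vartheta\le(\cos\vartheta)'\le b\sin^2\vartheta$, so $\tan(\vartheta/2)$ decays at a rate between $a$ and $b$. In $B_t$ we have $\vartheta\le C\rho^{0.9}$ by (3.1). Hence the variation of $\beta_\eta-\beta_{\eta_0}$ from $\Sigma_{t_0}$ to infinity is at most $C\lambda^{2b\tau}\rho^{1.8}\le C\rho^{1.7}$.

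(ii) Use (3.6) with $\epsilon=a^2/(100b)$. Choose $\tau'\le1/(4a)$ with $\Lambda\tau'/\ell\le a/(50b)$. By (L3),
$$\operatorname{osc}_{B_{t+\tau'T}}\zeta_\eta\ge C^{-1}\lambda^{-a/(25b)}\operatorname{osc}_{B_t}\zeta_\eta .$$
Suppose $\rho>\lambda^{-0.7}$. The error in (i) is then $O(\rho\lambda^{-0.35a/b})$, which is negligible on both balls. So $\rho_{t+\tau'T}\ge C^{-1}\lambda^{-0.04}\rho>\lambda^{-0.9}$. $\Box$

**Choice of the partitions.** Let $M$ be a large constant and $\bar k=\lceil4T/(aM)\rceil$. For $1\le k\le\bar k$, take a maximal $e^{-akM}$-separated set $\{z_i\}\subset X(\infty)$ and a radius $R_k\in[e^{-akM},2e^{-akM}]$. Let $\mathcal Q_k$ be generated by $\mathcal Q_{k-1}$ and the balls $B(z_i,R_k)$. Its atoms have diameter at most $4e^{-akM}$.

Let $u_k(\xi)\ge0$ be least such that $|D(\xi,z_i)-R_k|\ge e^{-a(kM+u_k(\xi))}$ for all $i$. Then
$$B(\xi,e^{-as})\subset Q_k(\xi)\quad\text{if } s\ge lM+u_l(\xi)\text{ for all }1\le l\le k.\tag{4.4}$$
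Only boundedly many $z_i$ lie within $3e^{-akM}$ of $\xi$. Indeed, the corresponding points $z_i(kM+1)$ are $2$-separated and at bounded mutual distance.

So if the radii are chosen independently and uniformly, $\mathbb P(u_k(\xi)>u)\le Ce^{-au}$. By exponential moments and Fubini's theorem, we can fix the radii so that $\sum_ku_k(\xi)\le C\bar k$ outside a set of measure $e^{-\bar k}$. Here $C$ does not depend on $M$.

Given $\epsilon_2>0$, take $d_0$ from Lemma 2.1(i). Call $\xi$ *typical* if this bound on $\sum u_k$ holds and $\xi([0,4T/a])$ spends time at most $\epsilon_2T$ at distance more than $d_0$ from $\Gamma o$. The other points form a set whose measure is bounded by a negative power of $\lambda$.

For $\mathcal I\subset\{0,\dots,\bar k-1\}$, let $Z(\xi,\mathcal I)$ be the set of $\eta\in V$ such that $\phi_\eta$ is coherent on $Q_k(\xi)$ for all $k\notin\mathcal I$.

**Lemma 4.4.** *Given $\epsilon_1\in(0,0.1)$, one can choose $\epsilon_2,M,c$ so that $2^{\bar k}\le\lambda^{\epsilon_1}$ and the following holds for large $\lambda$. Let $\xi\in U$ be typical, $\#\mathcal I\le\epsilon_2\bar k$, $t\in[T/(2b),T/a]$ and $\eta_0\in V$. Then*
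$$Z'=\{\eta\in Z(\xi,\mathcal I):\rho_t(\eta,\eta_0)\le\lambda^{-0.7}\}$$
*is a union of at most $\lambda^{\epsilon_1}$ sets of $\rho_t$-diameter at most $\lambda^{-0.9}$.*

**Proof.** Apply Proposition 3.2 with $\epsilon=a\epsilon_1/16$. Choose $c_1\in(0,1)$ so that $|\zeta|_j\le qe^\Lambda c_1$ implies $\operatorname{osc}_{\Sigma_{t_j}}\zeta\le1$. Put $\alpha=c_1/(100C_1\Lambda)$. Let $M_0$ be large in terms of these constants.

Let $j_0$ be the last index with $t_{j_0}\le t-C_0$. For $j_0\le j<J$ put $k=\lfloor t_j/M\rfloor$. Call $j$ *regular* if $j\in G$ and
$$t_j\ge t+C_0,\quad k\notin\mathcal I,\quad\Omega_{t_j}\subset Q_k(\xi),\quad t_j\le(k+1)M-M_0,\quad d(\xi(t_j),\Gamma o)\le d_0+\ell .$$
By typicality, (L1) and (4.4), the displayed conditions fail for at most $C(\epsilon_2+1/M)T+O(1)$ indices. Here $C$ may depend on $\ell$ and $M_0$, but not on $\epsilon_2$ or $M$. Fix $\epsilon_2$ small and $M$ large so that this number is at most $\epsilon_1T/(8\Lambda)$, that $e^{aM}\ge2$, and that $2^{\bar k}\le\lambda^{\epsilon_1}$. Proposition 3.2 then gives
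$$\sum_{j\text{ not regular}}\Delta_j\le\epsilon_1T/4+O(1).\tag{4.5}$$

*Claim. If $c$ is small enough, $j$ is regular, $\eta,\eta'\in Z'$ and $\zeta=\lambda(\zeta_\eta-\zeta_{\eta'})$, then $|\zeta|_{j+1}\le c_1$ implies $|\zeta|_j\le c_1$.*

Suppose not. By (3.4), $c_1<|\zeta|_j\le qe^\Lambda c_1$. So $\operatorname{osc}_{\Sigma_{t_j}}\zeta\le1$, while the oscillation on $\frac12\Sigma_{t_j}$ exceeds $c_1/\Lambda$. Put $\theta=\phi_\eta-\phi_{\eta'}$. By Lemma 4.3(i),
$$\theta=\zeta+\mathrm{const}+O(\lambda^{-0.19})\quad\text{on }\Omega_{t_j}.\tag{4.6}$$
Hence there are two discs of a fixed small radius in $\frac34\Sigma_{t_j}$ whose sets of endpoints $O_1,O_2$ satisfy
$$c_1/(2\Lambda)\le|\theta(\xi_1)-\theta(\xi_2)|\le2\qquad(\xi_1\in O_1,\ \xi_2\in O_2).\tag{4.7}$$

Both sets lie in $Q=Q_k(\xi)$. By (L2), each contains a ball of radius comparable to $e^{-at_j}$. Since $\xi(t_j)$ is at bounded distance from $\Gamma o$, (2.3) gives $\mu(O_i)>\alpha'\mu(Q)$. The constant $\alpha'>0$ depends only on the constants already fixed. We take $c=c(\alpha,\alpha')$.

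Let $\xi'\in O_1\cup O_2$. By (L2), the atom $Q_{k+1}(\xi')$ lies in $\Omega_{t_j}$. Its subatoms in $\mathcal Q_{k+1+i}$ correspond to subsets of $\Sigma_{t_j}$ of diameter at most $Ce^{-aM_0-aiM}$. So (4.6) and the choice of $M_0$ give
$$\|\theta\|_{Q_{k+1}(\xi')}\le Ce^{-aM_0}+C2^{\bar k}\lambda^{-0.19}\le\alpha .$$
Both $\phi_\eta$ and $\phi_{\eta'}$ are coherent on $Q$. Lemma 4.2 therefore provides $\xi_i\in O_i$ with $|e^{i\theta(\xi_1)}-e^{i\theta(\xi_2)}|\le2C_1\alpha$. This contradicts (4.7) and proves the claim.

Let $A_j$ be the least number of sets of $|\cdot|_j$-diameter at most $c_1$ into which $\{\lambda\zeta_\eta:\eta\in Z'\}$ can be divided. By (3.2), $|\zeta_\eta|_J\le C\lambda^{-2}$, so $A_J\le1$. For regular $j$, the claim gives $A_j\le A_{j+1}$. For every $j$, comparing volumes gives $A_j\le5^qe^{\Delta_j}A_{j+1}\le e^{2\Delta_j}A_{j+1}$.

By (4.5), $A_{j_0}\le\lambda^{\epsilon_1}$. By (L3) and Lemma 4.3(i), the resulting subsets of $Z'$ have $\rho_t$-diameter $O(\lambda^{-1})$. $\Box$

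**Proof of Proposition 4.1.** Choose $\epsilon_1\in(0,0.1)$ with $\epsilon_1(2+1/(a\tau'))\le0.1a\kappa_1/b$. Let $\xi$ and $\mathcal I$ be as in Lemma 4.4, and consider the levels $t=T/(2b)+i\tau'T$.

At the first level beyond $T/a$, the whole of $V$ has $\rho_t$-diameter at most $\lambda^{-0.9}$. Now descend one level at a time. By Lemmas 4.3(ii) and 4.4, a subset of $Z(\xi,\mathcal I)$ of diameter at most $\lambda^{-0.9}$ at one level splits into $\lambda^{\epsilon_1}$ such sets at the level below. There are at most $1+1/(a\tau')$ steps.

Take $\eta,\eta'$ in one of the final sets. By (3.1), their angle at $x=\xi(T/(2b))$ is $O(\lambda^{-0.81})$. By (2.2),
$$(\eta|\eta')\ge(\eta|\eta')_x-|x|\ge0.31\,T/b-C.$$
So each final set has measure $O(\lambda^{-0.3a\kappa_1/b})$ by Lemma 2.1(ii).

There are at most $\lambda^{\epsilon_1}$ choices of $\mathcal I$. Thus, for typical $\xi\in U$, the $\eta\in V$ whose phase fails to be coherent at most $\epsilon_2\bar k$ times have measure $O(\lambda^{-0.2a\kappa_1/b})$. Integrating (4.2) in $\eta$ gives the bound
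$$\mu\{\xi\text{ not typical}\}+C\lambda^{-0.2a\kappa_1/b}+(1-c)^{\epsilon_2\bar k}.$$
Each term is bounded by a negative power of $\lambda$. $\Box$

## 5. Continuation of the Poincaré series

Fix $y\in X$ and $f'\in\mathrm{Lip}$. For $\sigma=\Re s>\delta$, define a linear form on $\mathrm{Lip}$ by
$$\mathcal P_s(f)=\sum_\gamma f(\gamma y)f'(\gamma^{-1}o)e^{-s|\gamma y|}.$$

**Proposition 5.1.** *There is $\epsilon\in(0,\delta)$, independent of $y$ and $f'$, such that*
$$\mathcal P_s-\frac{\mu_y(f')\,\mu}{\|\mu_{BM}\|(s-\delta)}$$
*extends holomorphically to the strip $\delta-\epsilon<\sigma<\delta+2$, with values in $\mathrm{Lip}^*$ and norm at most $C_y\|f'\|(1+|s|)^2$.*

We cut each geodesic from $o$ at its first passage near $\Gamma o$ after a time $L\ge1$. Let $\chi$ equal $1$ on $(-\infty,r_0]$, vanish on $[r_0+1,\infty)$, and be affine in between. Order the elements with $|g|\ge L$ by nondecreasing length, and put
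$$\chi_g(z)=\chi\big((o|z)_{go}\big),\qquad\varphi_g=\chi_g\prod_{h\text{ before }g}(1-\chi_h),\qquad\varphi_\infty=\prod_h(1-\chi_h).$$
Then $\varphi_\infty+\sum_g\varphi_g=1$ on $X$. Let $S=\{g:\varphi_g\not\equiv0\}$.

**Lemma 5.2.** *The following hold with constants independent of $L$.*

*(i) For $t\ge L$, $\#\{g\in S:t\le|g|\le t+1\}\le Ce^{\delta t-2\kappa(t-L)}$. The same bound, with $C=C_y$, holds for $\{g:\varphi_\infty(gy)>0\}$.*

*(ii) $\varphi_g(gz)=0$ unless $(g^{-1}o|z)\le r_0+1$, and $\|\varphi_g\circ g\|\le C$.*

**Proof.** (i) Suppose $\varphi_g(z)>0$. Then $go$ is at bounded distance from $[o,z]$. Between the times $L+r_0$ and $|g|-r_0-1$, this geodesic does not come within $r_0$ of $\Gamma o$, so it stays in one horoball. Let $g_1o$ be $r_0$-close to its entry point.

Unless $|g|\le L+C$, we thus have $g=g_1p$ with $|g_1|\le L+C$, $p\in\Pi_C$ and $|p|\le|g|-|g_1|+C$. Sum (2.5) over $g_1$. The second assertion is proved in the same way.

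(ii) The first statement holds because $\chi_g(gz)=\chi((g^{-1}o|z))$. Next, $\chi_h(z)$ is a fixed Lipschitz function of $e^{a|h|}D(ho,z)$, so its Lipschitz constant for $D$ is $O(e^{a|h|})$. For a given $z$, only boundedly many $\chi_h(z)$ are nonzero in each unit range of $|h|$. Hence $\varphi_g$ has Lipschitz constant $O(e^{a|g|})$. By (2.1), $g$ contracts $D$ by a factor $O(e^{-a|g|})$ on $\{(g^{-1}o|\cdot)\le r_0+2\}$, and the bound follows. $\Box$

**Proof of Proposition 5.1.** Let $\epsilon\le\min\{\kappa,a/16\}$, and let $s$ lie in the strip. By Lemma 5.2(i),
$$\sum_{g\in S,\ |g|\ge L+u}e^{-\sigma|g|}\le Ce^{\epsilon L-\kappa u}\qquad(u\ge0).\tag{5.1}$$

*A renewal equation.* Put
$$w_g(z)=\varphi_g(gz)e^{-s(|gz|-|z|)}=e^{-s|g|}\varphi_g(gz)e^{2s(g^{-1}o|z)},\qquad\mathcal L_sf=\sum_{g\in S}w_g\cdot f\circ g .$$
The function $w_g\in\mathrm{Lip}$ depends holomorphically on $s$. It satisfies $\sup|w_g|\le Ce^{-\sigma|g|}$ and $\|w_g\|\le C(1+|s|)e^{-\sigma|g|}$.

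Insert the partition of unity into $\mathcal P_s$ and write $\gamma=gh$. For $\sigma>\delta$ this gives $\mathcal P_s(1-\mathcal L_s)=\mathcal T_s$, where
$$\begin{aligned}\mathcal T_s(f)={}&\sum_\gamma\varphi_\infty(\gamma y)f(\gamma y)f'(\gamma^{-1}o)e^{-s|\gamma y|}\\&+\sum_{g,h}w_g(hy)f(ghy)\big[f'(h^{-1}g^{-1}o)-f'(h^{-1}o)\big]e^{-s|hy|}.\end{aligned}$$
When $w_g(hy)\ne0$, the bracket is $O_y(\|f'\|e^{-a|h|})$ by (2.1). So $\mathcal T_s$ is holomorphic in the strip, and $\|\mathcal T_s\|\le C_y\|f'\|Le^{\epsilon L}$. It remains to invert $1-\mathcal L_s$, and we may choose $L$ according to the size of $\Im s$.

Define $\mathrm{ev}:\mathrm{Lip}\to\ell^\infty(S)$ by $\mathrm{ev}f=(f(go))_g$. Define $W:\ell^\infty(S)\to\mathrm{Lip}$ by $Wu=\sum u_gw_g$. The operator $W$ is compact, because $\sum\|w_g\|<\infty$. We have
$$\mathcal L_s=W\mathrm{ev}+\mathcal E_s,\qquad\mathcal E_sf=\sum_gw_g\,(f\circ g-f(go)).$$
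On the support of $w_g$, (2.1) bounds both the size and the Lipschitz constant of $f\circ g-f(go)$ by $Ce^{-a|g|}\|f\|$. Hence
$$\|\mathcal E_s\|\le C(1+|s|)e^{(\epsilon-a)L}.\tag{5.2}$$

*Large imaginary part.* Suppose $\lambda<|\Im s|<4\lambda$ with $\lambda$ large, and take $L=(4/a)\ln\lambda$. Let $\mathbb M=\mathrm{ev}\,W$. We claim that $\|\mathbb M^2\|\le1/2$ if $\epsilon$ is small. For $\|u\|_\infty\le1$,
$$\|\mathbb M^2u\|_\infty\le C\sum_{h\in S}e^{-\sigma|h|}\Big|\sum_{g\in S}u_gw_g(ho)\Big|.\tag{5.3}$$
By (5.1), discarding the terms with $|g|>2L$ or $|h|>2L$ costs $O(e^{2\epsilon L-\kappa L})$.

Let $\rho=\lambda^{-\kappa_2}$, with $\kappa_2\in(0,1)$ to be chosen. Cover the unit sphere at $o$ by caps of radius $\rho^{b/a}$. By (2.2), this divides the points $ho$ into $O(\rho^{-(n-1)b/a})$ classes of $D$-diameter $O(\rho)$. In each class, replace the amplitude $\varphi_g(gho)e^{2\sigma(g^{-1}o|ho)}$ by its value at one point of the class. The total cost is $O(\rho e^{2\epsilon L})$.

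Put $O(g)=B(\overline{go},e^{-a|g|})$. By (2.3), $\mu(O(g))\asymp e^{-\delta|g|}$. Any point belongs to $O(L)$ of these balls with $|g|\le2L$.

For a given class, let $V$ be the union of the balls $O(h)$. Let $U$ be the union of the balls $O(g^{-1})$ over those $g$ with nonzero amplitude. Then $(\xi|\eta)\le r_0+2$ on $U\times V$. On $O(g^{-1})\times O(h)$ we have $(\xi|\eta)=(g^{-1}o|ho)+O(\lambda^{-4})$.

We may therefore replace $e^{2i\Im s\,(g^{-1}o|ho)}$ by the mean of $e^{2i\Im s\,(\xi|\eta)}$ over $O(g^{-1})\times O(h)$, at a total cost $O(\lambda^{-3}e^{2\epsilon L})$. The sums over $g$ and $h$ are then bounded by integrals over $U$ and $V$ with densities $O(Le^{2\epsilon L})$. By Proposition 4.1 and Cauchy–Schwarz, (5.3) is at most
$$CL^2e^{4\epsilon L}\big(e^{-\kappa L}+\rho+\lambda^{-3}+\rho^{-(n-1)b/a}\lambda^{-\kappa_0/2}\big).$$
Choosing $\kappa_2$ small, and then $\epsilon$ small, proves the claim.

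Since $e^{\epsilon L}\le\lambda^{1/4}$, the inverse $(1-W\mathrm{ev})^{-1}=1+W(1-\mathbb M)^{-1}\mathrm{ev}$ has norm $O(\lambda^{3/2})$. By (5.2), $\|\mathcal E_s\|=O(\lambda^{-11/4})$. So $1-\mathcal L_s$ is invertible, and $\mathcal P_s$ extends with norm $O_y(\|f'\|\lambda^2)$.

*Bounded imaginary part.* On the remaining rectangle, fix $L$ so large that $\|\mathcal E_s\|\le1/2$ and $\|\mathcal L_{\delta+1}\|<1$. By the analytic Fredholm theorem, $(1-\mathcal L_s)^{-1}$ is meromorphic there. After decreasing $\epsilon$, it has no poles with $\delta-2\epsilon<\sigma<\delta$.

The continuations on different rectangles agree, since they agree for $\sigma>\delta$. Finally, for $\Re s_0=\delta$, (2.4) shows that $(s-s_0)\mathcal P_s(f)$ has a limit as $s\to s_0$ horizontally from the right. The limit is $0$ if $s_0\ne\delta$, and $\mu(f)\mu_y(f')/\|\mu_{BM}\|$ if $s_0=\delta$. This determines the poles on that line. $\Box$

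## 6. Error terms and the Margulis function

We need a standard Tauberian lemma and a variant of Landau's theorem.

**Lemma 6.1.** *Let $0<\epsilon<\delta$. Let $\nu$ be a positive measure on $[0,\infty)$ whose Laplace transform $Z$ converges for $\sigma>\delta$. Suppose that $Z(s)-z/(s-\delta)$ extends holomorphically to $\delta-\epsilon<\sigma<\delta+2$ and is bounded there by $A(1+|s|)^3$, where $|z|\le A$. Then $\nu[0,R]=ze^{\delta R}/\delta+O(Ae^{(\delta-\epsilon/8)R})$.*

**Proof.** Convolve $R\mapsto\nu[0,R]$ with a smooth probability density on $[0,h]$, rescaled from a fixed one. Apply Laplace inversion and move the contour to $\sigma=\delta-\epsilon/2$. The convolution equals
$$ze^{\delta R}/\delta+O\big(Ahe^{\delta R}+Ah^{-3}e^{(\delta-\epsilon/2)R}\big).$$
Its values at $R$ and $R+h$ enclose $\nu[0,R]$. Take $h=e^{-\epsilon R/8}$. $\Box$

**Lemma 6.2.** *Let $\nu$ be a measure on $X$ with $\int e^{-s|z|}d\nu<\infty$ for $s>\delta$. Let the functions $h_z(s)$ be holomorphic and uniformly bounded on a disc about $\delta$, real for real $s$, with $\inf_z h_z(\delta)>0$. Suppose that $G(s)=\int e^{-s|z|}h_z(s)\,d\nu(z)$ extends holomorphically near $\delta$. Then $\int e^{-s|z|}d\nu<\infty$ for some $s<\delta$.*

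**Proof.** For $s>\delta$ close to $\delta$, put $I_k=\int|z|^ke^{-s|z|}d\nu/k!$. Apply Leibniz's formula to $G^{(k)}(s)$, with Cauchy's estimates for $G$ and $h_z$. This gives $C,\rho>0$, independent of $s$, such that
$$\rho^kI_k\le C\Big(1+\sum_{i<k}\rho^iI_i\Big).$$
So $I_k\le C((1+C)/\rho)^k$. Hence $\int e^{-(s-u)|z|}d\nu<\infty$ for all $u<\rho/(1+C)$, and we may take $s-\delta<u$. $\Box$

**Unfolding a cusp.** This construction uses neither bounded geometry nor the gap. Fix $x\in X$. Let $H$ be a horoball centred at the fixed point $\xi_P$ of $P$, small enough to miss $\Gamma x$. Take $r$ such that $\partial H$ lies within distance $r$ of $Po$. For $p\in P$, put
$$\Theta_p(w)=\chi\big((w|\xi_P)_{po}-r\big).$$
If $w\notin H$, the ray $[w,\xi_P)$ crosses $\partial H$, so some $\Theta_p(w)$ equals $1$. If $\Theta_e(w)\Theta_p(w)\ne0$, this ray passes near both $o$ and $po$, which lie on one horosphere. So $|p|$ is bounded. Therefore
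$$\Theta=\Theta_e\big/\max\Big\{1,\sum_p\Theta_p\Big\}$$
belongs to $\mathrm{Lip}$. It satisfies $\mu(\Theta)>0$, and $\sum_p\Theta(pw)=1$ for $w\notin H$.

If $\Theta(w)>0$ and $w\notin H$, the projection of $w$ on $H$ is at bounded distance from $o$. By convexity of $H$, we get $(w|z)\le C_2$ for all $z\in H\cup Po$. Put
$$f_{z,s}=\Theta\,e^{2s\min\{(\cdot|z),C_2\}}.$$
In the strip, $\|f_{z,s}\|\le C(1+|s|)$ uniformly in $z$. Moreover $\mu(f_{z,\delta})\ge\mu(\Theta)$. Let $\mathcal P_s$ be the series of §5 with $y=x$ and $f'=1$. For $z\in H\cup Po$ and $\sigma>\delta$,
$$\sum_{w\in\Gamma x}e^{-sd(w,z)}=\sum_{p\in P}\sum_{w\in\Gamma x}\Theta(w)e^{-sd(w,pz)}=\sum_{p\in P}e^{-s|pz|}\mathcal P_s(f_{pz,s}).\tag{6.1}$$

Choose a fundamental domain made of a relatively compact set $\mathcal K$ and fundamental domains for $P_i$ in such horoballs $H_i$, one for each cusp. Changing the horoball affects neither $\omega(P_i)$ nor the convergence of $\int_{H_i}e^{-\delta|z|}dz$. Indeed, the radial flow between two concentric horoballs is bi-Lipschitz with bounded displacement.

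**Proof of Theorem 1.4.** The function $v_X(x,R)$ is the integral of $v_\Gamma(x,z,R)$ over the fundamental domain. For $z\in H_i$, as in (6.1),
$$v_\Gamma(x,z,R)=\sum_{p\in P_i}\ \sum_{w\in\Gamma x,\ d(w,pz)\le R}\Theta(w),$$
and $d(w,pz)=|w|+|pz|+O(1)$ in the nonzero terms. By §2(b), (2.4) and Fatou's lemma,
$$e^{-\delta R}v_\Gamma(x,z,R)\le C\sum_pe^{-\delta|pz|},\qquad c_\Gamma(x,z)\ge C^{-1}\sum_pe^{-\delta|pz|}.$$
The integral of this sum over the cusp is $\int_{H_i}e^{-\delta|z|}dz=\delta\int_0^\infty e^{-\delta R}\mathcal F_{P_i}(R)\,dR$.

If all these integrals are finite, dominated convergence applies. Otherwise Fatou's lemma gives the limit $+\infty=m(x)$. Since $c_\Gamma(x,z)$ is proportional to $\|\mu_x\|\|\mu_z\|$, finiteness of $m$ implies $m\in L^1(\bar X)$. $\Box$

**Proof of Theorem 1.1.** Assume (a). It suffices to prove (b) for $f,f'\ge0$, and then it follows from Proposition 5.1 and Lemma 6.1. The estimate for $v_\Gamma$ follows in the same way, because for $f'=1$,
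$$\sum_\gamma e^{-sd(x,\gamma y)}=e^{-s|x|}\mathcal P_s\big(e^{2s(x|\cdot)}\big).$$

Assume (b). With $y=o$ and $f'=1$, partial summation continues $(s-\delta)\mathcal P_s$ holomorphically near $\delta$, with value $\mu/\|\mu_{BM}\|$ at $\delta$. Use (6.1) with $x=z=o$. Apply Lemma 6.2 to the counting measure on $Po$, with $h_z(s)=(s-\delta)\mathcal P_s(f_{z,s})$ and $G(s)=(s-\delta)\mathcal P_s(1)$. This gives $\delta^+(P)<\delta$.

To deduce mixing from (b), we reverse Roblin's computation. By a partition of unity, regard $u,v$ as compactly supported functions on $UX$. Use the Hopf coordinates $(\xi,\eta,\tau)$, where $\tau=-\beta_\eta$ at the base point and
$$d\mu_{BM}=e^{2\delta(\xi|\eta)}d\mu(\xi)\,d\mu(\eta)\,d\tau .$$
The functions $u$, $v$ and $\partial_\tau v$ are Lipschitz in these coordinates, for the distance $D$. Put
$$A(\eta,\tau)=\int u(\xi,\eta,\tau)e^{2\delta(\xi|\eta)}d\mu(\xi),\qquad B(\xi,\tau)=\int v\big(\xi,\eta,\tau+2(\xi|\eta)\big)e^{2\delta(\xi|\eta)}d\mu(\eta).$$

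The correlation equals $\sum_\gamma\int u\cdot v\circ\gamma^{-1}g_t\,d\mu_{BM}$, and only terms with $|\gamma|=t+O(1)$ occur. In such a term substitute $\eta=\gamma\eta'$. This introduces the density $e^{-\delta|\gamma|+2\delta(\gamma^{-1}o|\eta')}$, and $v$ is evaluated at
$$\big(\gamma^{-1}\xi,\ \eta',\ \tau+t-|\gamma|+2(\gamma^{-1}o|\eta')\big).$$
On the relevant supports, (2.1) shows that $\gamma\eta'$ and $\gamma^{-1}\xi$ are $O(e^{-at})$-close to $\overline{\gamma o}$ and $\overline{\gamma^{-1}o}$. So the correlation is
$$\int\sum_\gamma e^{-\delta|\gamma|}A(\overline{\gamma o},\tau)\,B(\overline{\gamma^{-1}o},\tau+t-|\gamma|)\,d\tau+O(e^{-at}).$$
Now write
$$e^{-\delta|\gamma|}B(\cdot,\tau+t-|\gamma|)=-\int_{|\gamma|}^\infty\partial_R\big[e^{-\delta R}B(\cdot,\tau+t-R)\big]dR$$
and apply (b) for each $R=t+O(1)$. After decreasing $\epsilon$ if necessary, we obtain
$$\|\mu_{BM}\|^{-1}\iint A\,d\mu\,d\tau\iint B\,d\mu\,d\tau+O(e^{-\epsilon t}).$$
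The two integrals are $\mu_{BM}(u)$ and $\mu_{BM}(v)$. $\Box$

**Proof of Theorem 1.2.** Let $Y=\mathcal K\sqcup\bigsqcup_iH_i$, and put $f_{z,s}=e^{2s(\cdot|z)}$ for $z\in\mathcal K$. Integrating (6.1) over the fundamental domain gives
$$Z(s):=\int_Xe^{-sd(x,z)}dz=\int_Ye^{-s|z|}\mathcal P_s(f_{z,s})\,dz.\tag{6.2}$$
The integral $\int_{H_i}e^{-s|z|}dz$ has abscissa of convergence $\omega(P_i)$.

Suppose that $\omega(P_i)<\delta$ for all $i$. Proposition 5.1 and (6.2) continue $Z$ to a strip whose width does not depend on $x$. There $Z$ has only a simple pole at $\delta$, and it grows like $O(|s|^3)$. Lemma 6.1 gives the estimate, and Theorem 1.4 identifies the leading coefficient.

Conversely, suppose that the estimate holds at some $x$. Then $\omega(P_i)\le\delta$, and $(s-\delta)Z(s)$ is holomorphic near $\delta$. Apply Lemma 6.2 to the volume on $Y$, with $h_z(s)=(s-\delta)\mathcal P_s(f_{z,s})$. This gives $\omega(P_i)<\delta$ for all $i$. $\Box$

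**Proof of Corollary 1.3.** By [DPPS, §2],
$$\omega(P)\le\max\{\delta^+(P),\,2(\delta^+(P)-\delta^-(P))\},\qquad\tfrac{(n-1)a}2\le\delta^-(P)\le\delta^+(P)\le\tfrac{(n-1)b}2 .$$
If $\Gamma$ is neither exotic nor sparse, the first inequality gives $\omega(P)\le\delta^+(P)<\delta$.

If $b\le2a$, the second shows that $\Gamma$ is not sparse and that $\delta^+(P)\le(n-1)a$. By [PSa, Theorem 1.2], $\delta>(n-1)a$ unless the curvature is constantly $-a^2$. In that case $\delta^+(P)=\delta/2$. So $\Gamma$ is not exotic. $\Box$
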